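\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb CP}
\newcommand{\CPb}{\overline{\mathbb CP^2}}
\newcommand{\HS}{\mathcal S}
\newcommand{\PP}{\mathcal P}
\newcommand{\conn}{\mathbin{\#}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\lk}{lk}
\numberwithin{equation}{section}

\title{Closed exotic definite 4-manifolds with no second homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

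\begin{abstract}
We construct an integral homology 4-sphere with infinitely many smooth structures. They remain distinct after connected sum with arbitrary homotopy spheres and after any number of blow-ups. The same holds for $S^1\times Y$ whenever $Y$ is a closed oriented 3-manifold whose fundamental group has an element of order four, for example $Y=L(4,1)$. The obstruction is Miyazawa's degree in real Seiberg--Witten theory. By a different method, we also construct exotic definite 4-manifolds with fundamental group any cyclic group of order divisible by four.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Donaldson found the first exotic closed orientable 4-manifold in 1987 \cite{Don1}, and for a long time every such example had an indefinite intersection form. The first definite one is due to Levine, Lidman and Piccirillo \cite[Theorem 1.2]{LLP}. It is homeomorphic to $Z_0\conn4\CPb$, where $Z_0$ is a rational homology sphere with fundamental group $\Z/2$. Stipsicz and Szab\'o then found infinitely many such manifolds \cite{SS1} and lowered $b_2$ from $4$ to $1$ \cite{SS2}. Later work enlarged the list of fundamental groups to include $\Z/(4m+2)$ \cite{BSS}, $\Z/2\times\Z/2$ \cite{HNP}, and some infinite groups \cite{CT}; see also \cite{LT}. The usual method is to compute the Seiberg--Witten or Ozsv\'ath--Szab\'o invariants of a finite cover. It has not reached $b_2=0$. For $Z_0$ it would require an exotic $S^2\times S^2$; see \cite{LP,Wue,Bay} for recent work in that direction.

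A preprint of December 2026 announces exotic 4-spheres \cite{OAI}. If it is correct, then connected sum with these spheres changes the smooth structure of many small 4-manifolds, including definite ones \cite{Ver,HFS}. We neither use nor verify that work. The examples below are of a different kind, in the following sense.

\begin{definition}
Connected oriented smooth 4-manifolds $X$ and $X'$ are \emph{strongly distinct} if $X\conn N$ is not diffeomorphic to $X'\conn N'$ for any closed, simply connected, negative definite $N$ and $N'$. Homotopy spheres count as negative definite, and diffeomorphisms need not preserve orientation.
\end{definition}

In this paper we bring the second Betti number of an exotic definite manifold down to zero, and we remove the first homology as well. To our knowledge, these are the first closed orientable 4-manifolds with $b_2=0$ that are homeomorphic and strongly distinct.

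\subsection{Constructions of small exotica}

For an odd prime $p$, let $\Sigma_p$ be the Brieskorn sphere $\Sigma(2,3,3p-2)$. Let $\tau$ be complex conjugation on $\Sigma_p$, and let $M_p$ be the mapping torus of $\tau$. In Lemma \ref{lem:collapse} we find a circle $\gamma\subset M_p$ that generates $H_1(M_p)\cong\Z$ and satisfies
\begin{equation}\label{eq:collapse}
\pi_1(M_p)/\ncl{\gamma^4}\cong\Z/4 .
\end{equation}
Let $\PP=\{1,3,5,7,11,\dots\}$ consist of $1$ and the odd primes.

\begin{construction}\label{con:Xp}
Let $E_p$ be the exterior of $\gamma$ in $M_p$, and put $E_1=S^1\times D^3$. Given an oriented 4-manifold $X$, a circle $\delta$ in its interior, and $p\in\PP$, let $X_p$ be the result of replacing a tubular neighborhood $\nu\delta$ by $E_p$. Thus $X_1=X$.
\end{construction}

We apply this first to a homology sphere.

\begin{construction}\label{con:S}
Let $A$ be an integral homology 4-sphere with a Riemannian metric of nonpositive sectional curvature; these exist by \cite{RT}. A shortest non-contractible loop $\alpha\subset A$ is an embedded closed geodesic. Let $P^\circ$ be the Poincar\'e sphere $P$ with an open ball removed. Define $\HS$ by replacing $\nu\alpha$ with $S^1\times P^\circ$. Choose $\delta\subset\{\mathrm{pt}\}\times P^\circ$ of order four in $\pi_1(P)\cong SL_2(\mathbb F_5)$, and form the manifolds $\HS_p$.
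\end{construction}

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item The manifolds $\HS_p$, $p\in\PP$, are irreducible integral homology 4-spheres. They are pairwise homeomorphic and pairwise strongly distinct.
\item For every $n\ge0$, the manifold $\HS\conn n\CPb$ has the integral cohomology ring of $\#_n\CPb$ and admits infinitely many strongly distinct smooth structures.
\end{enumerate}
\end{theorem}

Here irreducible means that every connected sum decomposition has a homotopy sphere summand. By Donaldson's theorem \cite{Don2}, part (2) covers, up to orientation, every definite form of a closed smooth 4-manifold.

If we allow $b_1=1$, the topological type can be taken to be a very familiar one.

\begin{theorem}\label{thm:bundle}
Let $Y$ be a closed, connected, oriented 3-manifold such that $\pi_1(Y)$ has an element of order four. Then every oriented $Y$-bundle over $S^1$ admits infinitely many strongly distinct smooth structures. In particular, so do $S^1\times P$ and $(S^1\times L(4,1))\conn n\CPb$ for every $n\ge0$.
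\end{theorem}

Thus there are closed orientable exotic 4-manifolds with Euler characteristic $0$, with $\pi_2=0$, and with abelian fundamental group. For comparison, \cite[Theorem 1.8]{LLP} gives an exotic $(S^1\times Y)\conn2\CP^2\conn9\CPb$ for every rational homology sphere $Y$. Under our hypothesis on $\pi_1(Y)$, none of the eleven extra summands is needed.

\subsection{The obstruction}

Our starting point is Miyazawa's construction of exotic projective planes in $S^4$ \cite{Miy}. He sums with a 2-knot whose real Seiberg--Witten degree is not $1$, and whose group collapses to $\Z/2$ when the square of the meridian is killed. A collapse of this kind already underlies the fake $\R P^4$ of Cappell and Shaneson \cite{CS}.

There are two difficulties in using this idea on closed orientable manifolds. First, the natural host for a loop of order two is $S^1\times\R P^3$, but the antipodal map of $S^3$ has no real spin$^c$ structure. We therefore pass to order four, and obtain \eqref{eq:collapse} by replacing the meridian of a twist-spun knot with a different loop. Changes of meridian appear in the work of Plotnick \cite{Plo}, and Miyazawa, Park and Taniguchi showed that the degree of a 2-knot depends only on the manifold obtained by surgery on it \cite[Theorem 1.8]{MPT}.

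Second, the degree that we use is not defined on the finite covers of a homology sphere. We instead treat it as an obstruction to embedding $E_p$, and apply it to compact subsets of an infinite cover. Related compactness arguments appear in \cite[Proposition 4.3]{LLP} and \cite{DHHRS}.

\subsection{Further results}

The modification in Construction \ref{con:Xp} is local, so it also applies to cobordisms.

\begin{theorem}\label{thm:scob}
For $Y$ as in Theorem \ref{thm:bundle}, there are infinitely many strongly distinct smooth $s$-cobordisms from $Y$ to itself, each homeomorphic rel boundary to $Y\times[0,1]$.
\end{theorem}

The groups in Theorems \ref{thm:main} and \ref{thm:bundle} are infinite. For finite groups we have the following extension of \cite[Theorem 1.2]{LLP}, whose proof is independent of the rest of the paper.

\begin{theorem}\label{thm:cyclic}
Let $k\ge2$ and $n\ge4$. There is a closed negative definite smooth 4-manifold with $\pi_1\cong\Z/2k$ and $b_2=n$, and every such manifold admits infinitely many strongly distinct smooth structures.
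\end{theorem}

For odd $k$, infinitely many smooth structures were found in \cite{BSS}, for all $n\ge1$. We believe that the case of even $k$ is new.

\begin{remark}
One would like to have $b_2=0$ and a finite fundamental group at the same time, and in particular strongly distinct smooth structures on $Z_0$. We do not prove this. Remark \ref{rem:limit} explains where our method stops.
\end{remark}

\subsection*{Organization}
Section \ref{sec:background} recalls the degree. In Section \ref{sec:blocks} we study the manifolds $E_p$ and show that inserting them preserves the homeomorphism type. Section \ref{sec:obstruction} contains the smooth obstruction, and Section \ref{sec:exotica} uses it to prove Theorems \ref{thm:main}, \ref{thm:bundle} and \ref{thm:scob}. Theorem \ref{thm:cyclic} is proved in Section \ref{sec:cyclic}.

\section{Real Seiberg--Witten background}\label{sec:background}

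Let $W$ be a compact oriented 4-manifold with an orientation-preserving smooth involution $\iota$, such that $W/\iota$ is connected. A superscript $-$ denotes the $(-1)$-eigenspace of $\iota^*$. We write
\[
U(W)=(W\smallsetminus\operatorname{Fix}\iota)/\iota ,
\]
and we let $\ell\in H^1(U(W);\Z/2)$ be the class of the double cover.

A \emph{real spin$^c$ structure} is a spin$^c$ structure together with an antilinear involution of the spinor bundles that covers $\iota$ and respects Clifford multiplication. If $\iota$ is free and real spin$^c$ structures exist, they form a torsor over $H^2(W/\iota;\Z_\ell)$, where $\Z_\ell$ is the local system defined by $\ell$. A spin structure to which $\iota$ lifts with square $-1$ determines a real spin$^c$ structure, called a \emph{real spin structure}. Such a lift exists for any invariant spin structure if $W$ is connected and $\iota$ fixes a surface. See \cite{Bar} for these facts.

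We will only consider $W$ that is closed and connected, or whose boundary is one of the following:
\begin{itemize}
\item $S^1\times S^2$, with the involution $(z,x)\mapsto(-z,x)$;
\item $S^3\sqcup S^3$, with the involution that exchanges the components.
\end{itemize}

\begin{definition}
Such a manifold $W$, with a real spin$^c$ structure $\mathfrak s$, is \emph{balanced} if $H^1(W;\R)^-=0$, the intersection form is negative definite on $H^2(W;\R)^-$, and $c_1(\mathfrak s)^2=\sigma(W)$.
\end{definition}

Each of the two boundaries has $H^1(\,\cdot\,;\R)^-=0$. Each also has an invariant metric of positive scalar curvature, with an equivariant orientation-reversing isometry. The only real solution of the Seiberg--Witten equations on it is therefore a nondegenerate reducible, the grading correction vanishes, and the real Floer spectrum of \cite[\S2]{Miy} is $S^0$. Hence, for balanced $W$, the real Bauer--Furuta invariant is a stable map $S^0\to S^0$. We write $\deg W\in\Z_{\ge0}$ for the absolute value of its nonequivariant degree. It is an invariant of $(W,\iota,\mathfrak s)$, introduced by Miyazawa. We need three known facts about it.

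\begin{theorem}\label{thm:facts}
\leavevmode
\begin{enumerate}
\item \cite[Proposition 1.3(3)]{Bar} Suppose that $W$ is closed and balanced, $\mathfrak s$ is a real spin structure, and $\iota$ preserves a metric of positive scalar curvature. Then $\deg W=1$.
\item \cite[Theorem 2.12]{Miy} Suppose that a closed balanced $W$ is the union of invariant balanced pieces $W_0$ and $W_1$ along one of the two boundaries above, and that $W_0$ is connected. Then $\deg W=\deg W_0\cdot\deg W_1$.
\item \cite[\S4]{Miy} For $k\ge1$, let $K\subset S^3$ be the Montesinos knot that is the branch set of complex conjugation on $\Sigma(2,3,6k+1)$. The double cover of $S^4$ branched along the $2$-twist spin of $K$, with its real spin structure, has degree $2k+1$.
\end{enumerate}
\end{theorem}

The gluing theorem cited in (2) expresses the invariant of $W$ as the Spanier--Whitehead pairing of the relative invariants. This is a product of degrees when the Floer spectrum is $S^0$. Statement (3) combines the formula $|\deg(\text{$2$-twist spin of }K)|=|\deg K|$, for knots of determinant one, with the computation of $|\deg K|$ for these knots; see also \cite[Theorem 5.1 and Corollary 1.6]{KPT}. The first case is the pretzel knot $P(-2,3,7)$, with degree $3$.

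The following consequence is standard; compare \cite{Bar}.

\begin{lemma}\label{lem:sum}
Let $W$ be closed and balanced, and let $N$ be closed, simply connected and negative definite. Let $W'$ be obtained from $W$ by equivariantly summing two copies of $N$ at a free orbit. Then $W'$ has a balanced real spin$^c$ structure, and $\deg W'=\deg W$.
\end{lemma}

\begin{proof}
By \cite{Don2}, $N$ has a spin$^c$ structure with $c_1^2=\sigma(N)$. Put it on one copy of the punctured manifold $N^\circ$ and its conjugate on the other. Then $N^\circ\sqcup N^\circ$ is balanced, and so is $W'$. A real configuration on $N^\circ\sqcup N^\circ$ is an ordinary configuration on $N^\circ$, so the real invariant is the map underlying the ordinary Bauer--Furuta invariant \cite{BF}. This is an $S^1$-equivariant self-map of a sphere $(\R^a\oplus\C^b)^+$ with degree $\pm1$ on the fixed set. It therefore has degree $\pm1$. The same is true for $S^4$ in place of $N$, and Theorem \ref{thm:facts}(2) gives the result.
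\end{proof}

\section{Building blocks}\label{sec:blocks}

\subsection{Blocks and their degrees}

\begin{definition}
A \emph{block} is a compact, connected, oriented 4-manifold $E$ with boundary $S^1\times S^2$, such that $H_1(E)\cong\Z$ is generated by $S^1\times\{\mathrm{pt}\}$ and the infinite cyclic cover of $E$ is acyclic.
\end{definition}

The inclusion $S^1\to E$ is then a homology equivalence for every coefficient system pulled back from $\Z$. So the connected double cover $\widetilde E$ is a homology circle, and
\begin{equation}\label{eq:vanish}
H^2(E;\Z_\ell)=H^2(\partial E;\Z_\ell)=0,\qquad H^*(\widetilde E;\R)^-=H^*(\partial\widetilde E;\R)^-=0 .
\end{equation}
The two spin structures on $E$ pull back to the same spin structure on $\widetilde E$. The other spin structure on $\widetilde E$ is invariant and does not descend, so the deck transformation lifts to it with square $-1$. By \eqref{eq:vanish}, this gives the only real spin$^c$ structure on $\widetilde E$, and its restriction is the only one on $\partial\widetilde E$. Thus $\widetilde E$ is balanced, and we put $\deg E=\deg\widetilde E$.

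\begin{lemma}\label{lem:replace}
Let $W$ be closed and balanced, and let $E\subset U(W)$ be a block with $\ell|_E\ne0$. Let $W'$ be obtained by replacing $\widetilde E$ with $\widetilde E'$, for another block $E'$. Then $W'$ is balanced, and there is an integer $m$ such that
\[
\deg W=m\deg E,\qquad \deg W'=m\deg E'.
\]
Moreover, $\deg(S^1\times D^3)=1$.
\end{lemma}

\begin{proof}
Let $W_0$ be the closure of $W\smallsetminus\widetilde E$. It is connected, because $W$ and $\partial W_0$ are. Its real spin$^c$ structure extends over $\widetilde E'$, by uniqueness on the boundary. By \eqref{eq:vanish}, the Mayer--Vietoris sequence and Novikov additivity, both $W_0$ and $W'$ are balanced. Apply Theorem \ref{thm:facts}(2) and take $m=\deg W_0$.

For the last statement, let $W$ be the round $S^4$ with the rotation fixing an unknotted $S^2$, and let $E=S^1\times D^3$ be the exterior of the branch set. Then $\deg E$ divides $\deg W=1$.
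\end{proof}

\subsection{The blocks \texorpdfstring{$E_p$}{Ep}}

Fix an odd prime $p$ and put $n=3p-2$. Then $n=6k+1$ with $2k+1=p$. Choose a base point in $\Sigma_p$ fixed by $\tau$, and let $\mu\subset M_p$ be the circle that it sweeps out. We have
\[
\pi_1(M_p)=\pi_1(\Sigma_p)\rtimes\langle\mu\rangle ,
\]
and $\mu^2$ is central.

\begin{lemma}\label{lem:collapse}
There is a circle $\gamma\subset M_p$ that generates $H_1(M_p)$ and satisfies \eqref{eq:collapse}.
\end{lemma}

\begin{proof}
The map $(x,y,z)\mapsto[x^2:y^3:z^n]$ is the Seifert fibration of $\Sigma_p$ over the orbifold $S^2(2,3,n)$. The involution $\tau$ covers the reflection in a circle through the three cone points. Let $h\in\pi_1(\Sigma_p)$ be the class of a regular fiber. Then $\langle h,\mu^2\rangle$ is an abelian normal subgroup of $\pi_1(M_p)$, and the quotient is the reflection group
\[
\Delta=\langle a,b,c\mid a^2,\ b^2,\ c^2,\ (ac)^2,\ (ab)^3,\ (bc)^n\rangle .
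\]
The subgroup $\pi_1(\Sigma_p)$ maps onto the orientation-preserving subgroup of $\Delta$, and $\mu$ maps to a reflection. We may therefore choose $\gamma\in\pi_1(\Sigma_p)\mu$ mapping to $abc$. It generates $H_1(M_p)$.

We claim that $\Delta/\ncl{(abc)^4}$ has order at most two; this is an instance of the collapse of Coxeter's groups \cite{Cox}. Put $e=ac$. The element $be=bac$ is conjugate to $cba=(abc)^{-1}$. So in the quotient
\[
a^2=b^2=e^2=(ae)^2=(ab)^3=(be)^4=1 .
\]
These are the Coxeter relations for the symmetry group of the cube, in which the Coxeter element $bae$ has order $6$. Since $bae=bc$, we get $(bc)^6=1$. As $(bc)^n=1$ and $n\equiv1\pmod 6$, it follows that $b=c$. Then $(ab)^2=(ab)^3=1$, so $a=b$. This proves the claim.

The group $\pi_1(M_p)/\ncl{\gamma^4}$ thus has an abelian normal subgroup of index at most two, so it is solvable. The perfect group $\pi_1(\Sigma_p)$ has trivial image in it. It is therefore the quotient of $H_1(M_p)=\Z$ by $4\Z$.
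\end{proof}

\begin{lemma}\label{lem:degree}
With either orientation, $E_p$ is a block of degree $p$.
\end{lemma}

\begin{proof}
Let $E$ be the exterior of any circle generating $H_1(M_p)$. Its infinite cyclic cover is the exterior of a proper line in $\Sigma_p\times\R$ that has intersection number $\pm1$ with $\Sigma_p$. This is acyclic, so $E$ is a block.

The double cover $\widetilde M_p$ is the union of the double covers of two blocks, so it has a balanced real spin$^c$ structure. Fix one. By Theorem \ref{thm:facts}(2) and Lemma \ref{lem:replace},
\[
\deg\widetilde M_p=\deg E\cdot\deg(S^1\times D^3)=\deg E .
\]
So $\deg E$ does not depend on the circle; compare \cite[Theorem 1.8]{MPT}. It does not depend on the orientation either. Indeed, since $\tau=\tau^{-1}$, reflection of the base circle is an orientation-reversing diffeomorphism of $M_p$.

Now take the circle $\mu$. By Zeeman's theorem \cite{Zee}, its exterior $E$ is the exterior of the $2$-twist spin of the knot $K$ in Theorem \ref{thm:facts}(3). The branched double cover of this 2-knot is obtained from $S^4$, with its rotation, by replacing the block $S^1\times D^3$ with $E$. It is a homology sphere, so it has only one real spin$^c$ structure \cite[Theorem 2.2]{Miy}. By Lemma \ref{lem:replace} its degree is $\deg E$. Hence $\deg E=2k+1=p$.
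\end{proof}

Removing a circle from a 4-manifold does not change the fundamental group. So $\pi_1(E_p)=\pi_1(M_p)$, and $\gamma$ corresponds to the circle factor of $\partial E_p$.

\begin{lemma}\label{lem:sphere}
For $d\in\{2,4\}$, let $E_p^{(d)}$ be the $d$-fold cyclic cover of $E_p$. Any closed manifold $E_p^{(d)}\cup(S^2\times D^2)$ is a homotopy sphere.
\end{lemma}

\begin{proof}
Put $G=\pi_1(E_p)$ and $G_d=\pi_1(E_p^{(d)})$. By \eqref{eq:collapse}, the normal closure of $\gamma^d$ in $G$ is $G_d$. Since $G=G_d\langle\gamma\rangle$, every $G$-conjugate of $\gamma^d$ is a $G_d$-conjugate. So $\gamma^d$ normally generates $G_d$, and the closed manifold is simply connected. Its Euler characteristic is $2$.
\end{proof}

\subsection{The homeomorphism type}

The identity of $S^1\times S^2$ extends to a map $E_p\to S^1\times D^3$, because $H^1(E_p)\to H^1(\partial E_p)$ is an isomorphism. This gives a \emph{collapse map} $X_p\to X$, equal to the identity outside $E_p$.

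\begin{proposition}\label{prop:homeo}
Let $X$ be connected, and suppose that $\delta^4=1$ in $\pi_1(X)$.
\begin{enumerate}
\item The collapse map is an isomorphism on fundamental groups. The image of $\pi_1(E_p)$ in $\pi_1(X_p)$ is generated by $\delta$.
\item Suppose that $\delta$ lies in the interior of a compact, connected, codimension-zero submanifold $D\subset X$, that $\pi_1(D)$ is finite, and that $\delta^4=1$ in $\pi_1(D)$. Then $X_p$ is homeomorphic to $X$, by the identity outside $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $p\neq1$. By van Kampen's theorem, $\pi_1(X_p)$ is the quotient of $\pi_1(X)*\pi_1(E_p)$ by the relation $\delta=\gamma^{\pm1}$. This forces $\gamma^4=1$. By \eqref{eq:collapse}, the factor $\pi_1(E_p)$ may then be replaced by $\langle\gamma\mid\gamma^4\rangle$, and (1) follows.

For (2), recall that $\Sigma_p$ bounds a compact contractible topological 4-manifold, and that $\tau$ extends over it as a homeomorphism \cite{Fre,FQ}. Let $Q$ be the mapping torus of this extension. Then $\partial Q=M_p$, and the inclusion $\nu\gamma\to Q$ is a homotopy equivalence. It is simple because $\operatorname{Wh}(\Z)=0$. Form the topological 5-manifold
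\[
V=(D\times[0,1])\cup Q
\]
by identifying $\nu\delta\times\{1\}$ with $\nu\gamma$. This is a cobordism from $D$ to $D_p$ that is a product along $\partial D$. By the sum formula for torsion, $D\to V$ is a simple homotopy equivalence. By (1), applied to $D$, the inclusion $D_p\to V$ is an isomorphism on fundamental groups. Poincar\'e--Lefschetz duality with $\Z[\pi_1(D)]$ coefficients then shows that it is a homotopy equivalence. So $V$ is an $s$-cobordism rel boundary. Finite groups are good, so $V$ is a topological product \cite[Theorem 7.1A]{FQ}. Hence $D_p$ is homeomorphic to $D$ rel boundary.
\end{proof}

\section{An embedding obstruction from covers}\label{sec:obstruction}

Write $L=L(4,1)$. For a connected 4-manifold $X$ and a subgroup $H\cong\Z/4$ of $\pi_1(X)$, let $X_H$ be the corresponding cover of the interior of $X$. Let $\ell_H$ be the nonzero class in $H^1(X_H;\Z/2)$.

\begin{definition}
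We call $X$ \emph{tame} if, for every such $H$, every compact subset of $X_H$ has a connected open neighborhood that embeds smoothly in $L\times\R$, in such a way that the nonzero class of $H^1(L\times\R;\Z/2)$ pulls back to the restriction of $\ell_H$.
\end{definition}

Since $L\times\R$ has an orientation-reversing diffeomorphism, the embeddings can be taken to preserve orientation.

We will compare everything with one model. Let $W_*=S^2\times S^2$, with the involution that exchanges the factors and with its real spin structure. The space $H^2(W_*;\R)^-$ is spanned by a class of square $-2$, so $W_*$ is balanced. By Theorem \ref{thm:facts}(1), $\deg W_*=1$. The quotient is $\CP^2$, and $U_*=U(W_*)$ is the complement of a conic. Its double cover $W_*\smallsetminus\text{diagonal}$ is homotopy equivalent to $S^2$, so $\pi_1(U_*)=\Z/2$. The conic has self-intersection $4$, so a punctured tubular neighborhood of it gives an embedding
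\begin{equation}\label{eq:model}
L\times\R\subset U_*,\qquad \ell|_{L\times\R}\ne0 .
\end{equation}

\begin{proposition}\label{prop:distinct}
Let $X$ be a tame oriented 4-manifold, and let $\delta$ have order four in $\pi_1(X)$. Then the manifolds $X_p$, $p\in\PP$, are pairwise strongly distinct.
\end{proposition}

\begin{proof}
Suppose that $X_p\conn N'$ is diffeomorphic to $X'=X_q\conn N$, where $p\ne q$ and $N,N'$ are closed, simply connected and negative definite. By symmetry we may assume $p\ne1$. Collapsing $E_q$, and collapsing $N$ to a ball disjoint from $\nu\delta$, gives a map $X'\to X$. By Proposition \ref{prop:homeo}(1), it identifies the fundamental groups. By the same proposition, $X'$ contains a copy $E$ of $\pm E_p$ such that the image $H$ of $\pi_1(E)$ is cyclic of order four. We will embed $E$ in the quotient of a balanced manifold whose degree is a power of $q$.

\emph{Step 1: lifting.} The inclusion of $E$ lifts to an embedding in $X'_H$. The class $\ell_H$ is nonzero on $E$, because $\pi_1(E)$ maps onto $H$.

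The preimage of $\delta$ in $X_H$ is a locally finite union of circles $\delta_i$. Each covers $\delta$ with some degree $d_i\in\{1,2,4\}$, and has order $4/d_i$ in $H$. In particular,
\begin{equation}\label{eq:parity}
\ell_H(\delta_i)\ne0\quad\text{if and only if}\quad d_i=1 .
\end{equation}
The cover $X'_H$ is obtained from $X_H$ by replacing each $\nu\delta_i$ with the cyclic cover $E_q^{(d_i)}$, and by summing a copy of $N$ at each lift of the ball. The collapse map lifts to $c\colon X'_H\to X_H$.

\emph{Step 2: transplanting.} The compact set $c(E)$ meets only finitely many of the tubes $\nu\delta_i$ and of the lifted balls. By tameness and \eqref{eq:model}, a connected neighborhood of the union of $c(E)$ with these tubes and balls embeds in $U_*$, preserving orientation and pulling $\ell$ back to $\ell_H$. Perform the corresponding finitely many replacements and sums in $U_*$, and call the result $U$. Pull $\ell$ back to $U$ by the collapse map $U\to U_*$. Then $U$ contains $E$, and $\ell|_E=\ell_H|_E\ne0$. The changes take place in a compact subset of $U_*$. Restoring the diagonal to the double cover of $U$ therefore gives a closed manifold $W$ with an involution, such that $U(W)=U$.

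\emph{Step 3: the degree of $W$.} If $d_i\ne1$, then \eqref{eq:parity} shows that $\delta_i$ is null-homotopic in $U_*$, since $\pi_1(U_*)=\Z/2$. Homotopy implies isotopy for links in a 4-manifold. So we may move these circles to unknots in small disjoint balls, away from the other tubes and balls. The exterior of an unknotted circle in $S^4$ is $S^2\times D^2$. By Lemma \ref{lem:sphere}, the replacement along each of these circles is a connected sum with a homotopy sphere.

Thus $U$ is obtained from $U_*$ by summing with simply connected negative definite manifolds, and by replacing some number $r\ge0$ of blocks $S^1\times D^3$, on which $\ell\ne0$, with $E_q$. By Lemmas \ref{lem:sum}, \ref{lem:replace} and \ref{lem:degree}, $W$ is balanced and
\[
\deg W=q^r\deg W_*=q^r .
\]

On the other hand, Lemma \ref{lem:replace} applied to the block $E\subset U(W)$ shows that $\deg E=p$ divides $\deg W$. This is impossible, since $p$ is prime and $q$ is $1$ or a different prime.
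\end{proof}

\section{Exotic manifolds with \texorpdfstring{$b_2=0$}{b2=0}}\label{sec:exotica}

\subsection{Bundles and cobordisms}

\begin{lemma}\label{lem:tame3}
For every closed, connected, oriented 3-manifold $Y$, the product $Y\times\R$ is tame.
\end{lemma}

\begin{proof}
Write $Y=Y_1\conn\cdots\conn Y_m$ with each $Y_j$ prime. By geometrization, the universal cover of $Y_j$ is $S^3$, $\R^3$ or $S^2\times\R$, so it is an open subset of $S^3$. Moreover, $Y_j$ is a spherical space form if $\pi_1(Y_j)$ has torsion.

A subgroup $H\cong\Z/4$ is conjugate into some $\pi_1(Y_j)$. The cover $Y_H$ is then a connected sum, along a tree, of one copy of $S^3/H\cong\pm L$ and of copies of the universal covers of the summands. A compact subset of $Y_H$ lies in the part belonging to a finite subtree that contains the lens space. The interior of this part embeds in $\pm L\conn S^3\conn\cdots\conn S^3=\pm L$. The embedding respects the nonzero classes in $H^1(\,\cdot\,;\Z/2)$, because all the other pieces are simply connected. Now take the product with $\R$.
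\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:bundle} and \ref{thm:scob}]
Let $X$ be $Y\times[0,1]$ or an oriented $Y$-bundle over $S^1$. Every finite subgroup of $\pi_1(X)$ lies in $\pi_1(Y)$, so each $X_H$ is a cover of $Y\times\R$. By Lemma \ref{lem:tame3}, $X$ is tame.

An element of order four in $\pi_1(Y)$ is conjugate into the group of a spherical summand $Y_j$. Let $D=Y_j^\circ\times I$ lie in the interior of $X$, and choose $\delta\subset D$ of order four. The manifolds $X_p$ are homeomorphic to $X$ rel boundary by Proposition \ref{prop:homeo}. They are strongly distinct by Proposition \ref{prop:distinct}, and hence so are their blow-ups. When $X=Y\times[0,1]$, each $X_p$ is an $s$-cobordism, being a topological product.
\end{proof}

\subsection{Homology spheres}

We return to Construction \ref{con:S}. Since $A$ is aspherical, $\pi_1(A)$ is torsion-free, and
\begin{equation}\label{eq:pi1S}
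\pi_1(\HS)=\pi_1(A)*_{\langle\alpha\rangle}\bigl(\langle\alpha\rangle\times\pi_1(P)\bigr).
\end{equation}
In particular, $\delta$ has order four in $\pi_1(\HS)$.

\begin{lemma}\label{lem:tameS}
The manifold $\HS$ is tame.
\end{lemma}

\begin{proof}
The preimage of $\nu\alpha$ in the universal cover $\widetilde A$ is a locally finite family of disjoint tubes $\R\times D^3$ around geodesic lines. Let $\HS'$ be the cover of $\HS$ corresponding to the kernel of $\pi_1(\HS)\to\pi_1(A)$. It is obtained from $\widetilde A$ by replacing each tube with $\R\times P^\circ$. So $\pi_1(\HS')$ is a free product of copies of $\pi_1(P)$, one for each line. It contains every finite subgroup of $\pi_1(\HS)$.

We first show that each compact set $K\subset\widetilde A$ lies in the interior of a smooth 4-ball $B$ that meets every tube in the empty set or in a single piece $[s,t]\times D^3$. Fix slightly larger tubes, and enlarge $K$ so that it contains every normal disk of a larger tube that it meets. By the Cartan--Hadamard theorem, metric balls in $\widetilde A$ are smooth convex 4-balls. Choose one that contains $K$ in its interior and whose boundary is transverse to the lines. It meets finitely many lines, each in one arc. After a small perturbation, it meets sufficiently thin tubes around the lines in unions of normal disks. Expand the thin tubes to the given ones by a diffeomorphism that is supported in the larger tubes and preserves their normal disks. This preserves $K$, and carries the ball to the required $B$.

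Disjoint properly embedded arcs in a 4-ball are standard. So $B$, with its tubes, is diffeomorphic to $B^3\times I$ with vertical tubes. The part $\HS'_B$ of $\HS'$ lying over $B$ is therefore $Y^\circ\times I$, where $Y$ is a connected sum of copies of $\pm P$. Its fundamental group is the free product of the factors belonging to the lines that meet $B$, so it injects into $\pi_1(\HS')$.

Now let $H\cong\Z/4$, and take a compact subset of $\HS_H=\HS'_H$. Enlarge it so that it is connected and contains a loop generating $H$. Its image in $\HS'$ lies in the interior of some $\HS'_B$, so the set itself lies in one component of the preimage of $\HS'_B$. The fundamental group of this component both injects into and surjects onto $H$. The component is thus a subset of the cover of $Y\times\R$ corresponding to a subgroup $\Z/4$, and Lemma \ref{lem:tame3} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
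Since $P$ is a homology sphere, replacing $S^1\times D^3$ by $S^1\times P^\circ$ does not change homology. So $\HS$ is a homology sphere. Proposition \ref{prop:homeo}, with $D=P^\circ\times I$, shows that each $\HS_p$ is homeomorphic to $\HS$. By Lemma \ref{lem:tameS} and Proposition \ref{prop:distinct}, the $\HS_p$ are pairwise strongly distinct.

For irreducibility, suppose that $\pi_1(\HS)=G_1*G_2$. The group $\pi_1(A)$ has one end, so by the Kurosh subgroup theorem we may assume, after conjugating, that it lies in $G_1$. The centralizer of the nontrivial element $\alpha\in G_1$ then also lies in $G_1$. By \eqref{eq:pi1S}, $G_2$ is trivial. Hence any connected sum decomposition of $\HS_p$ has a simply connected summand. That summand has $b_2=0$, so it is a homotopy sphere. This proves (1).

Part (2) follows, since blow-ups of strongly distinct manifolds are strongly distinct.
\end{proof}

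\begin{remark}\label{rem:limit}
Let $W\to X$ be a connected double cover of a closed oriented 4-manifold. Multiplicativity of $\chi+\sigma$ gives
\[
\dim H^+(W)^- -\dim H^1(W;\R)^-=\tfrac12\bigl(\chi(X)+\sigma(X)\bigr).
\]
The right side is positive when $X$ is a finite cover of a rational homology sphere, so such a $W$ is never balanced. The argument for $\HS$ succeeds because compact subsets of its infinite covers do not see this positive part. When the fundamental group is finite, every cover is compact, and this is no longer possible.
\end{remark}

\section{Definite manifolds with finite cyclic fundamental group}\label{sec:cyclic}

In this section we prove Theorem \ref{thm:cyclic}. As in \cite{SS1}, we begin with a free involution of the rational elliptic surface. We combine it with an equivariant version of the link surgery of Fintushel and Stern \cite{FS}.

\subsection{Symmetric links}

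Fix $k\ge2$ and put $\zeta=e^{\pi i/k}$. The map $h(z,w)=(\zeta z,\zeta^2w)$ generates an action of $\Z/2k$ on $S^3\subset\C^2$. The action is free away from the axis $\{z=0\}$, which is the fixed set of $h^k$. Take an arc $\beta$ that embeds in the quotient, meets the axis exactly in its endpoints, and is radial near them. Then $\Lambda_0=\beta\cup h^k\beta$ is a knot, and the knots $\Lambda_i=h^i\Lambda_0$, $0\le i<k$, form a link $\Lambda$. The map $h^k$ is a strong inversion of each component. We call such a link \emph{symmetric}.

\begin{lemma}\label{lem:links}
There are symmetric links whose multivariable Alexander polynomials have arbitrarily large coefficients.
\end{lemma}

\begin{proof}
We first find a symmetric link with $\Delta_\Lambda\ne0$. A crossing change along a generic chord in the quotient lifts to $2k$ crossing changes and preserves symmetry.

Suppose that $k\ge3$, and use a chord from $\Lambda_0$ to $\Lambda_1$. Exactly two of its translates join these two components, and they are exchanged by $h^k$. This map preserves the orientation of $S^3$ and reverses both components, so the two crossing changes have the same sign. Thus $\lk(\Lambda_0,\Lambda_1)$ changes by $\pm2$, and we may assume that it is nonzero. By symmetry, $\lk(\Lambda_{j-1},\Lambda_j)\ne0$ for all $j$. The Torres formulas \cite{Tor} give $\Delta_{\Lambda_0\cup\Lambda_1}(1,1)=\pm\lk(\Lambda_0,\Lambda_1)$ and, for $j\ge2$,
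\[
\Delta_{\Lambda_0\cup\dots\cup\Lambda_j}(t_0,\dots,t_{j-1},1)\doteq\Bigl(\prod_{i<j}t_i^{\lk(\Lambda_i,\Lambda_j)}-1\Bigr)\Delta_{\Lambda_0\cup\dots\cup\Lambda_{j-1}} .
\]
By induction, $\Delta_\Lambda\ne0$.

Suppose that $k=2$. Then $h$ sends $(\Lambda_0,\Lambda_1)$ to $(\Lambda_1,-\Lambda_0)$, so the linking number is zero. Let $a_3$ be the coefficient of $z^3$ in the Conway polynomial. By the skein relation, changing a positive self-crossing of one component to a negative one increases $a_3$ by $\lambda^2$. Here $\pm\lambda$ are the linking numbers of the two lobes at the crossing with the other component. Choose a chord with both ends on $\beta$ for which $\lambda=1$. Its four translates give crossing changes of the same sign, and none of them alters the value of $\lambda^2$ for another. So $a_3$ changes by $\pm4$. One of the two links therefore has nonzero Conway polynomial, and hence $\Delta_\Lambda\ne0$.

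Finally, tie into $\beta$ a small knot with Alexander polynomial $mt-(2m-1)+mt^{-1}$. This multiplies $\Delta_\Lambda$ by the square of that polynomial in each variable. The lexicographically leading coefficient is multiplied by $m^{2k}$, and $m$ is arbitrary.
\end{proof}

\subsection{Equivariant link surgery}

The quadric $\sum x_i^2=0$ in $\CP^3$ has no real points. Blow up the eight base points of a generic real pencil of quadric sections. This gives a rational elliptic surface $R\to\CP^1$ with a free antiholomorphic involution $\iota$, covering complex conjugation. A regular fiber $F$ over a real point has a neighborhood $(\R/\Z)^2\times D^2$ on which
\[
\iota(x,y,u)=(x+\tfrac12,-y,\bar u).
\]
The exterior $R^\circ$ of $F$ is simply connected, with $\chi=12$ and $\sigma=-8$.

\begin{construction}
Let $\Lambda$ be a symmetric link. The map $g(s,v)=(s+\frac1{2k},h(v))$ generates a free action of $\Z/2k$ on $(\R/\Z)\times(S^3\smallsetminus\nu\Lambda)$. It permutes the $k$ boundary components cyclically. In meridian and longitude coordinates, $g^k$ acts on each of them by $(s,\theta_1,\theta_2)\mapsto(s+\frac12,-\theta_1,-\theta_2)$. This agrees with the action of $\iota$ on $\partial R^\circ$. So we may glue a copy of $R^\circ$ equivariantly to one boundary component, and use $g$ to carry the gluing to the others. The result is a closed manifold $R_\Lambda$ with a free, orientation-preserving action of $\Z/2k$. Let $X_\Lambda$ be the quotient.
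\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
The copies of $R^\circ$ kill the circle factor and the meridians of $\Lambda$, so $R_\Lambda$ is simply connected. It has $\chi=12k$ and $\sigma=-8k$. Hence $X_\Lambda$ has fundamental group $\Z/2k$, with $\chi=6$ and $\sigma=-4$. So it is negative definite with $b_2=4$.

By \cite{Don2} and the classification of Hambleton and Kreck \cite{HK}, closed smooth negative definite 4-manifolds with the same finite cyclic fundamental group and the same $b_2>0$ are homeomorphic; see \cite[\S2.1]{BSS}. It therefore suffices to find infinitely many strongly distinct $X_\Lambda$ and blow them up $n-4$ times.

Every orientation-preserving diffeomorphism of $\partial R^\circ$ extends over $R^\circ$ \cite[Theorem 8.3.11]{GS}. So $R_\Lambda$ is the link surgery manifold $E(1)_\Lambda$ of Fintushel and Stern. It has $b^+=2k-1>1$, and by \cite[\S3]{FS} its Seiberg--Witten invariant is
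\[
\mathcal{SW}_{R_\Lambda}=\Delta_\Lambda(t_0,\dots,t_{k-1}),\qquad t_i=\exp(2[T_i]),
\]
where $T_i$ is the product of the circle factor with a meridian of $\Lambda_i$. The classes $[T_i]$ are linearly independent, since Seifert surfaces of the $\Lambda_i$, capped off in the copies of $R^\circ$, give dual classes. So the largest absolute value of a Seiberg--Witten invariant of $R_\Lambda$ is the largest absolute value of a coefficient of $\Delta_\Lambda$.

If $N$ is closed, simply connected and negative definite, the universal cover of $X_\Lambda\conn N$ is the sum of $R_\Lambda$ with $2k$ copies of $N$. By the blow-up formula for negative definite summands (see \cite{KMT} and \cite[\S2.5]{BSS}), it has the same largest Seiberg--Witten invariant as $R_\Lambda$. Diffeomorphisms between these manifolds preserve orientation, because the signatures are negative. Lemma \ref{lem:links} now gives infinitely many strongly distinct $X_\Lambda$.
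\end{proof}

\begin{thebibliography}{DHHRS}

\bibitem[Bar]{Bar} D. Baraglia, \emph{Exotic embedded surfaces and involutions from Real Seiberg--Witten theory}, arXiv:2504.00281.

\bibitem[BF]{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants: I}, Invent. Math. \textbf{155} (2004), 1--19.

\bibitem[Bay]{Bay} R. \.I. Baykur, \emph{Exotic $S^2\times S^2$ candidates that are just fake}, arXiv:2610.04634.

\bibitem[BSS]{BSS} R. \.I. Baykur, A. I. Stipsicz, and Z. Szab\'o, \emph{Smooth structures on four-manifolds with finite cyclic fundamental groups}, arXiv:2406.09007.

\bibitem[CT]{CT} S. M. Camponovo and R. Torres, \emph{Smooth structures on definite four-manifolds with infinite fundamental group}, arXiv:2604.21317.

\bibitem[CS]{CS} S. E. Cappell and J. L. Shaneson, \emph{Some new four-manifolds}, Ann. of Math. \textbf{104} (1976), 61--72.

\bibitem[Cox]{Cox} H. S. M. Coxeter, \emph{The abstract groups $G^{m,n,p}$}, Trans. Amer. Math. Soc. \textbf{45} (1939), 73--150.

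\bibitem[DHHRS]{DHHRS} M. Davis, K. Hayden, J. Huang, D. Ruberman, and N. Sunukjian, \emph{Exotic aspherical 4-manifolds}, preprint, 2024.

\bibitem[Don1]{Don1} S. K. Donaldson, \emph{Irrationality and the $h$-cobordism conjecture}, J. Differential Geom. \textbf{26} (1987), 141--168.

\bibitem[Don2]{Don2} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem[FS]{FS} R. Fintushel and R. J. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. \textbf{134} (1998), 363--400.

\bibitem[Fre]{Fre} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FQ]{FQ} M. H. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[GS]{GS} R. E. Gompf and A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, American Mathematical Society, 1999.

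\bibitem[HK]{HK} I. Hambleton and M. Kreck, \emph{Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds}, J. Reine Angew. Math. \textbf{444} (1993), 79--100.

\bibitem[HNP]{HNP} R. Harris, P. Naylor, and B. D. Park, \emph{Exotic definite four-manifolds with non-cyclic fundamental group}, arXiv:2406.06413.

\bibitem[HFS]{HFS} \emph{Homotopy four-spheres, projective planes and circle surgery}, arXiv:2612.08655.

\bibitem[KPT]{KPT} S. Kang, J. Park, and M. Taniguchi, \emph{Cables of the figure-eight knot via real Fr{\o}yshov invariants}, arXiv:2405.09295.

\bibitem[KMT]{KMT} D. Kotschick, J. W. Morgan, and C. H. Taubes, \emph{Four-manifolds without symplectic structures but with nontrivial Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 119--124.

\bibitem[LT]{LT} R. Ladu and S. Tagliente, \emph{On smooth structures over 4-manifolds with fundamental group of even order}, arXiv:2603.29794.

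\bibitem[LLP]{LLP} A. S. Levine, T. Lidman, and L. Piccirillo, \emph{New constructions and invariants of closed exotic 4-manifolds}, arXiv:2307.08130.

\bibitem[LP]{LP} T. Lidman and L. Piccirillo, \emph{Distinguishing closed 4-manifolds by slicing}, arXiv:2505.14387.

\bibitem[Miy]{Miy} J. Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem[MPT]{MPT} J. Miyazawa, J. Park, and M. Taniguchi, \emph{A satellite formula for real Seiberg--Witten Floer homotopy types}, arXiv:2504.03270.

\bibitem[OAI]{OAI} OpenAI, \emph{Exotic four-spheres detected by Khovanov homology}, preprint, December 2026, as described in \cite{Ver}.

\bibitem[Plo]{Plo} S. P. Plotnick, \emph{Fibered knots in $S^4$---twisting, spinning, rolling, surgery, and branching}, Contemp. Math. \textbf{35} (1984), 437--459.

\bibitem[RT]{RT} J. G. Ratcliffe and S. T. Tschantz, \emph{Some examples of aspherical 4-manifolds that are homology 4-spheres}, Topology \textbf{44} (2005), 341--350.

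\bibitem[SS1]{SS1} A. I. Stipsicz and Z. Szab\'o, \emph{Exotic definite four-manifolds with non-trivial fundamental group}, arXiv:2308.08388.

\bibitem[SS2]{SS2} A. I. Stipsicz and Z. Szab\'o, \emph{Definite four-manifolds with exotic smooth structures}, J. Reine Angew. Math. (2024).

\bibitem[Tor]{Tor} G. Torres, \emph{On the Alexander polynomial}, Ann. of Math. \textbf{57} (1953), 57--89.

\bibitem[Ver]{Ver} A. Verjovsky, \emph{Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.

\bibitem[Wue]{Wue} B. J. Wuebben, \emph{Toward an exotic $S^2\times S^2$ and an exotic $\mathbb{CP}^2\#\overline{\mathbb{CP}}^2$}, arXiv:2608.17267.

\bibitem[Zee]{Zee} E. C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. \textbf{115} (1965), 471--495.

\end{thebibliography}

\end{document}
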